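\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\renewcommand{\thepart}{\Roman{part}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\lp}{{}^{\perp}}
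\newcommand{\wt}{\widetilde}
\newcommand{\into}{\hookrightarrow}

\begin{document}

\title[Elliptic Artin groups]{The word problem for elliptic Artin groups of type $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the word problem for the fundamental groups of the discriminant
complements of the three simple elliptic hypersurface singularities, also
known as the elliptic Artin groups of type $E$, and we determine their
centers. Both results come from an embedding into a new Garside group of
infinite type. Its lattice of simple elements is obtained from the poset
of exceptional subcategories of a tubular weighted projective line by
performing the completion of McCammond and Sulway at every rational slope
simultaneously.
\end{abstract}

\maketitle
\tableofcontents

The discriminant complement of a simple singularity has a spherical Artin
group as its fundamental group. In 1972 Brieskorn and Saito \cite{BS72}
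and Deligne \cite{De72} adapted the method of Garside to these groups,
solved their word problem and found their centers.

The next singularities in the classification are the simple elliptic ones,
$\wt E_6$, $\wt E_7$ and $\wt E_8$ \cite{Sa74}. The corresponding
fundamental groups are the \emph{elliptic Artin groups} of types
$E_6^{(1,1)}$, $E_7^{(1,1)}$ and $E_8^{(1,1)}$, also called extended or
double affine Artin groups. Finite presentations have been available since
van der Lek's thesis of 1983 \cite{vdL83,Ya00}. These are not Artin
presentations, so theorems about Artin groups do not apply to them, and to
our knowledge the word problem has remained open.

This article settles it in four steps. Let $A$ be one of the three groups,
and let $\X$ be the weighted projective line with weights $(p_1,p_2,p_3)$
equal to $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, respectively. Put
$p=\operatorname{lcm}(p_1,p_2,p_3)$ and $\mu=p_1+p_2+p_3-1$. The
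subcategories of the derived category of $\X$ that are generated by
exceptional collections form a poset $P$ with a partial product, and hence
define a group $G(P)$. This poset is not a lattice, and the first step
repairs it.

\begin{main}[Tubular Garside groups]\label{main:garside}
The poset $P$ embeds, with its partial product, in a lattice $L$ of finite
height whose interval group $G(L)$ is a Garside group of infinite type.
\end{main}

The second step shows that nothing collapses in the larger group.

\begin{main}[Dual subgroups]\label{main:subgroup}
The group $G(L)$ is obtained from $G(P)$ by amalgamating one explicit group
for each slope $q\in\Q\cup\{\infty\}$. In particular, $G(P)$ injects into
$G(L)$.
\end{main}

The third step identifies the subgroup.

\begin{main}[Dual presentations]\label{main:iso}
The elliptic Artin group $A$ is isomorphic to $G(P)$.
\end{main}

The last step extracts the consequences. Here $\Delta\in A$ denotes the
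product of a distinguished system of meridians.

\begin{main}[Elliptic Artin groups]\label{main:artin}
The elliptic Artin groups of types $E_6^{(1,1)}$, $E_7^{(1,1)}$ and
$E_8^{(1,1)}$ have a solvable word problem. They are torsion-free, and the
center of each is the infinite cyclic group generated by $\Delta^p$, where
$p=3$, $4$ and $6$, respectively.
\end{main}

\begin{figure}[h]
$\begin{array}{ccccc}
A & \cong & G(P) & \into & G(L)\\
  &       & \uparrow &   & \uparrow\\
  &       & G(D_q) & \into & G(F_q)
\end{array}$
\caption{The groups in this article. There is one lower row for each slope
$q$, and all the maps are injective.\label{fig:maps}}
\end{figure}

The strategy is due to McCammond and Sulway \cite{MS17}, who used it for
euclidean Artin groups. They restore the lattice property by factoring
translations along the components of the horizontal root system, and they
recover the original group as a factor of an amalgam. A euclidean Coxeter
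element has one vertical direction. In the elliptic setting there are
infinitely many, and each needs its own factored translations
(Figure~\ref{fig:maps}).

The closest earlier work on the elliptic side is that of Neaime
\cite{Ne25}, who constructed cancellative elliptic Artin monoids as a step
towards a Garside structure, and that of Baumeister, Burban, Neaime and
Schwabe \cite{BBNS25}, who studied posets such as $P$ as noncrossing
partition posets. Viewing noncrossing partitions as subcategories goes back
to Ingalls and Thomas \cite{IT09}, and Hanson and Reading \cite{HaRe} have
given such a model for the euclidean lattices of \cite{MS17}. The thick
subcategories of tubes and of weighted projective lines were described by
Cheng \cite{Ch26} and Elagin \cite{El24}; we include proofs of the few
facts about them that we use. Theorem~\ref{main:iso} follows the approach
of Bessis \cite{Be15} to dual presentations, and it relies on a theorem of
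Hertling and Roucairol \cite{HR18}.

\medskip\noindent\textbf{Overview:} Part~I collects the results that we
quote. Part~II treats a single tube, which plays the role of a middle group
in \cite{MS17}. Part~III constructs $L$, and Part~IV proves the four
theorems.

\part{Background}
This part has one section each on lattices, sheaves and singularities.

\section{Lattices and Garside structures}

All of our lattices arise from an orthogonality relation.

\begin{defn}[Orthogonality lattices]\label{def:orth}
Let $U$ be a set with a relation $\perp$ and a permutation $\tau$. Assume
that $X\perp X$ never holds, and that $X\perp Y$ is equivalent to
$Y\perp\tau X$. For $S\subset U$ put
\[
S^\perp=\{Y \mid X\perp Y \text{ for all } X\in S\},\qquad
\lp S=\{Y \mid Y\perp X \text{ for all } X\in S\}.
\]
Then $S^\perp=\lp(\tau S)=\tau(\lp S)$. The sets $S^\perp$ form a complete
lattice $Q$, the \emph{orthogonality lattice} of $U$. Its meet is
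intersection, its least element is $0=\emptyset$ and its greatest is
$\Delta=U$. The \emph{complements} $x\mapsto x^\perp$ and $x\mapsto\lp x$
are mutually inverse order-reversing bijections of $Q$. They satisfy
$x^{\perp\perp}=\tau x$ and $x\wedge\lp x=x\wedge x^\perp=0$.
\end{defn}

\begin{defn}[Products and weights]
When $y\le\lp x$ we say that the \emph{product} $xy$ is defined and equals
$x\vee y$. This partial product is associative because
$\lp(x\vee y)=\lp x\wedge\lp y$, and $x(\lp x)=(x^\perp)x=\Delta$. We call
$Q$ \emph{orthomodular} if $x<z$ implies that $z\wedge\lp x$ and
$z\wedge x^\perp$ are both nonzero. A \emph{weight} is a real function
$\ell$ on $Q$ that takes finitely many values, is positive away from $0$,
and is additive on products.
\end{defn}

\begin{lem}[Division]\label{lem:division}
If $Q$ is orthomodular and $x\le z$, then $z\wedge\lp x$ is the unique
solution of $xy=z$, and $z\wedge x^\perp$ is the unique solution of $yx=z$.
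\end{lem}

\begin{proof}
Let $y=z\wedge\lp x$. Then $xy\le z$ and $z\wedge\lp(xy)=y\wedge\lp y=0$,
so $xy=z$. If also $xy'=z$, then $y'\le y$ and
$y\wedge\lp y'=z\wedge\lp z=0$, so $y'=y$. The other assertion is
symmetric.
\end{proof}

In particular, factorizations of $\Delta$ can be rotated. If $xyv=\Delta$
then $yv=\lp x$, and therefore
\begin{equation}\label{eq:rotate}
y\,v\,(\tau^{-1}x)=\Delta .
\end{equation}

\begin{defn}[Interval groups]
For a subset $Q'\subset Q$ closed under products, let $G(Q')$ be the group
with generating set $Q'$ and a relation $x\cdot y=z$ for each product
$xy=z$ in $Q'$. If $Q'$ is also closed under complements, then
$\Delta x\Delta^{-1}=\tau x$ in $G(Q')$, because
$\Delta=x^\perp x=x^{\perp\perp}x^\perp$.
\end{defn}

By Lemma~\ref{lem:division}, an orthomodular $Q$ is an associative and
cancellative germ in which left and right divisibility both agree with the
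lattice order. A weight makes this germ Noetherian. These are the standard
conditions for a Garside germ, so we have the following; see
\cite[Chapter~VI]{DDGKM} and \cite{Be03,Di06}.

\begin{thm}[Garside structures]\label{thm:garside}
If $Q$ is orthomodular and has a weight, then $G(Q)$ is a Garside group,
possibly of infinite type, with simple elements $Q$ and Garside element
$\Delta$. It is torsion-free. Every element has a unique \emph{normal form}
$\Delta^rx_1\cdots x_k$ with $r\in\Z$, $x_j\in Q\setminus\{0,\Delta\}$ and
$\lp x_j\wedge x_{j+1}=0$. If $k\ge1$, then $x_1$ is the greatest simple
left divisor of $x_1\cdots x_k$ in the positive monoid.
\end{thm}

\section{Weighted projective lines}

Let $\cD$ be the bounded derived category of coherent sheaves on $\X$ over
$\C$. The category of sheaves is hereditary, so every object of $\cD$ is a
sum of shifted sheaves. We do not distinguish an object from its shifts.
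Write $\Hom^\bullet$ for morphisms of all degrees, $\chi$ for the Euler
form on $K_0(\cD)\cong\Z^\mu$, and $\langle S\rangle$ for the thick
subcategory generated by $S$. The relation $X\perp Y$ means
$\Hom^\bullet(X,Y)=0$.

\begin{defn}[Tubes and bricks]
A \emph{tube of rank $r$} is a category equivalent to the nilpotent
representations of an oriented $r$-cycle. Its indecomposables are uniserial
and are determined by their length and socle. A \emph{brick} is an object
whose endomorphism ring is $\C$. The bricks in a tube are the
indecomposables of length at most $r$. Those of length less than $r$ have
no self-extensions and are called \emph{exceptional}. We call those of
length exactly $r$ \emph{circular}.
\end{defn}

The next result is due to Geigle, Lenzing and Meltzer
\cite{GL87,LM93,LM00}.

\begin{thm}[Slopes]\label{thm:slopes}\hfill
\begin{enumerate}
\item There is an autoequivalence $\tau$ with
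$\Ext^1(X,Y)\cong\Hom(Y,\tau X)^*$, and $\tau^p$ fixes every sheaf up to
isomorphism.
\item Every indecomposable sheaf is semistable. The semistable sheaves of
slope $q=\deg/\rk\in\Q\cup\{\infty\}$ form an exact abelian subcategory
$\cC_q$, which is a sum of pairwise orthogonal tubes. Three of these have
ranks $p_1$, $p_2$, $p_3$, the others have rank one, and $\tau$ permutes
the simples of each tube cyclically. If $q>q'$ then
$\Hom(\cC_q,\cC_{q'})=0$.
\item A finitely generated group of autoequivalences of $\cD$ permutes the
subcategories $\langle\cC_q\rangle$ transitively.
\item The form $\chi$ is nondegenerate. The quadratic form $\chi(v,v)$ is
positive semidefinite, and its radical consists of the classes fixed by
$\tau$. For such a class $v$ and any class $u$,
\begin{equation}\label{eq:rr}
p\,\chi(u,v)=-p\,\chi(v,u)=\rk u\deg v-\deg u\rk v .
\end{equation}
\end{enumerate}
\end{thm}

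\begin{defn}[Exceptional collections]
A sequence $(E_1,\dots,E_k)$ of exceptional objects is an \emph{exceptional
collection} if $E_j\perp E_i$ for $i<j$. The subcategory $\cX$ that it
generates is an \emph{exceptional subcategory} of \emph{rank} $k$. The
collection is \emph{full} if $\cX=\cD$. Exceptional subcategories are
admissible, so a thick subcategory $\cY\supset\cX$ is generated by $\cX$
together with either of its orthogonals in $\cY$. The braid group $\Br_k$
acts on the collections generating $\cX$ by mutation. A standard generator
replaces an adjacent pair $(E,F)$ by $(F',E)$, where
$[F']=\pm([F]-\chi(E,F)[E])$.
\end{defn}

\begin{thm}[Mutations]\label{thm:mutations}
An exceptional object is determined by its class up to sign. If $\cX$ is an
exceptional subcategory of rank $k$, then every exceptional collection in
$\cX$ extends, on whichever side we choose, to one that generates $\cX$,
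and $\Br_k$ acts transitively on the collections that generate $\cX$.
\end{thm}

For $\cX=\cD$ see \cite{Me95,Me04}. A proper exceptional subcategory lies
in the orthogonal of an exceptional object. That orthogonal is the derived
category of a hereditary algebra \cite{GL91,Me04}, where \cite{CB93}
applies.

\section{Simple elliptic singularities}

We follow the conventions of \cite{HR18}.

\begin{defn}[Elliptic Artin groups]
The singularity $f=x^{p_1}+y^{p_2}+z^{p_3}$ is simple elliptic and has
Milnor number $\mu$. Its unfoldings fit into a family of polynomials with
base $M=\C\times B$. Here the first coordinate is the constant term, and
$B=\C^{\mu-2}\times\mathbb{H}$, where the upper half plane $\mathbb{H}$
carries the modulus. The \emph{discriminant} $\Sigma\subset M$ consists of
the polynomials having $0$ as a critical value, and $A=\pi_1(M-\Sigma)$.
The family is quasihomogeneous and topologically trivial along
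$\mathbb{H}$, so $A$ is also the fundamental group of the local
discriminant complement \cite{Lo78,vdL83}.
\end{defn}

\begin{defn}[Hurwitz action]
For a group $G$, the standard generators of $\Br_\mu$ act on $G^\mu$ by
replacing an adjacent pair $(a,b)$ with $(aba^{-1},a)$. Fix a point of $B$
with $\mu$ distinct critical values and a distinguished system of paths.
These determine meridians $a_1,\dots,a_\mu\in A$ and a distinguished basis
$\delta$ of the Milnor lattice, taken up to signs. Changing the paths by a
braid changes the meridians by the Hurwitz action and changes $\delta$ by
the same rule, with reflection in place of conjugation. Let $\mathcal B$ be
the orbit of $\delta$, and let $\Gamma\le\Br_\mu$ be its stabilizer.
\end{defn}

\begin{thm}[Jaworski, Hertling--Roucairol]\label{thm:hr}
On the locus in $M$ where the critical values are distinct, the map that
records them is a covering of the space of $\mu$-element subsets of $\C$.
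For a fixed distinguished system of paths, taking vanishing cycles is a
bijection from a fiber of this covering to $\mathcal B$.
\end{thm}

These are Theorems~6.2 and~7.1 of \cite{HR18}. They give the following
description of $A$.

\begin{prop}[Universal property]\label{prop:universal}
For every group $G$, evaluation on $(a_1,\dots,a_\mu)$ is a bijection from
the homomorphisms $A\to G$ to the tuples in $G^\mu$ fixed by $\Gamma$.
\end{prop}

\begin{proof}
This is the Zariski--van Kampen argument. The discriminant has a monic
equation of degree $\mu$ in the first coordinate. So the projection
$M-\Sigma\to B$ has a continuous section, given by a large real constant
term. Over the locus $B^\circ$ where the critical values are distinct, the
projection is a bundle of punctured planes. The fundamental group of this
bundle is the semidirect product of the free group on the $a_j$ with
$\pi_1(B^\circ)$, which acts through its braid monodromy.

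Each irreducible component of the hypersurface $B-B^\circ$ has irreducible
preimage in $M-\Sigma$. Restoring that preimage kills one meridian, which
we may take inside the section. Since $B$ is simply connected, these
meridians normally generate $\pi_1(B^\circ)$. Thus $A$ is presented by the
$a_j$ and the relations saying that the braid monodromy fixes
$(a_1,\dots,a_\mu)$. The covering of Theorem~\ref{thm:hr} has total space
$\C\times B^\circ$ and fiber $\mathcal B$, so the braid monodromy group is
$\Gamma$.
\end{proof}

\begin{prop}[Bases and collections]\label{prop:bases}
As a $\Br_\mu$-set, $\mathcal B$ is isomorphic to the set of full
exceptional collections in $\cD$.
\end{prop}

\begin{proof}
By Gabrielov's theorem \cite[\S2.6]{HR18}, $f$ has a distinguished basis
whose Stokes matrix is the tensor product of the standard Stokes matrices
of types $A_{p_i-1}$. For our three weight types, $\cD$ is the derived
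category of the tensor product of the path algebras of the linear quivers
$A_{p_i-1}$ \cite{KLM13}. The simple modules of that algebra, ordered
lexicographically, form a full exceptional collection with this same matrix
as its Euler matrix. Identify the two bases. Mutation of classes is then
reflection for the symmetrized form, so the two braid actions agree.
Theorem~\ref{thm:mutations} shows that full collections form one orbit and
are determined by their classes.
\end{proof}

\part{Tubes}
This part describes the lattice of one tube and the group that it defines.

\section{Bricks and tube lattices}

Circular bricks are the counterparts of the factored translations in
\cite{MS17}. They are rarely orthogonal to anything.

\begin{lem}[Circular bricks]\label{lem:circular}
Let $C$ be a circular brick in a tube $\cT\subset\cC_q$. If $Y$ is an
indecomposable sheaf of slope different from $q$, or a circular brick in
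$\cT$, then neither $C\perp Y$ nor $Y\perp C$ holds.
\end{lem}

\begin{proof}
The class of $C$ is fixed by $\tau$, so the first case follows from
\eqref{eq:rr}. In the second case, note that every simple object of $\cT$
is the socle of some quotient of $C$. The quotient with the same socle as
$Y$ embeds in $Y$, so $\Hom(C,Y)\ne0$. Likewise $\Hom(Y,C)\neq0$.
\end{proof}

\begin{lem}[Generation]\label{lem:generation}
Every thick subcategory $\cX\subset\cD$ is generated by its bricks. If none
of them is circular, then $\cX$ is exceptional.
\end{lem}

\begin{proof}
Suppose that an indecomposable sheaf in $\cX$ is not a brick. It has a
nonzero noninvertible endomorphism. The cone of this map is the sum of its
cokernel and its shifted kernel, so the kernel and the image lie in $\cX$.
Both are shorter objects of the same tube, and induction proves the first
claim.

For the second, choose a maximal exceptional collection in $\cX$. If its
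orthogonal in $\cX$ were nonzero, it would contain a brick. That brick
would be exceptional and would extend the collection.
\end{proof}

\begin{defn}[Tube lattices]
Let $\cT\subset\cC_q$ be a tube of rank $r\ge2$. By Serre duality its
finite set of bricks satisfies Definition~\ref{def:orth}. Let $N$ be the
orthogonality lattice. An element of $N$ is \emph{big} if it contains a
circular brick, and \emph{small} otherwise.
\end{defn}

\begin{prop}[Tube lattices]\label{prop:tube}\hfill
\begin{enumerate}
\item The small elements of $N$ are precisely the sets of bricks of the
exceptional subcategories of $\langle\cT\rangle$. Their ranks are less than
$r$.
\item In a factorization $\Delta=xyv$ in $N$, exactly one factor is big.
\item The lattice $N$ is orthomodular. It has a weight $\ell$ that equals
the rank on small elements and has $\ell(\Delta)=r-\frac13$.
\end{enumerate}
\end{prop}

\begin{proof}
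(1) Each element of $N$ is the set of bricks of a thick subcategory. If the
element is small, then this subcategory is exceptional by
Lemma~\ref{lem:generation}. Conversely, let $\cX\subset\langle\cT\rangle$
be exceptional, with left orthogonal $\cX'$ in $\langle\cT\rangle$. Then
$\cX$ is the right orthogonal of the bricks of $\cX'$, so the bricks of
$\cX$ form an element of $N$.

The classes of $\cT$ span a lattice of rank $r$, and by \eqref{eq:rr} the
class of a circular brick lies in the kernel of $\chi$ on it. On the span
of an exceptional collection, $\chi$ is nondegenerate. Hence $\cX$ has rank
less than $r$, and $\langle\cT\rangle$ is not exceptional. So $\cX'$ is not
exceptional either, and it contains a circular brick. By
Lemma~\ref{lem:circular}, $\cX$ does not.

(2) At most one factor is big by Lemma~\ref{lem:circular}. By (1), a
product of small elements is small, whereas $\Delta$ is big.

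(3) Let $x\le z$. Suppose first that $x$ is small and that $z\wedge\lp x$
or $z\wedge x^\perp$ is zero. Then an orthogonal of $\langle x\rangle$ in
$\langle z\rangle$ has no bricks and therefore vanishes. Since
$\langle x\rangle$ is admissible, $x=z$. Suppose next that $x$ is big, so
that $\lp z\le\lp x$ are small by (2). If $z\wedge\lp x=0$, then
$\lp x\wedge(\lp z)^\perp=0$, and the first case gives $\lp z=\lp x$. The
argument for $z\wedge x^\perp$ is symmetric.

For big $x$ define $\ell(x)=r-\frac13-\ell(\lp x)$, which is at least
$\frac23$. The values of $\ell$ on the factors of $\Delta=xyv$ add up to
$r-\frac13$. Indeed, by \eqref{eq:rotate} we may assume that $x$ is the big
factor, and then $\lp x=yv$. Applying this to $\Delta=x\,y\,\lp(xy)$ and to
$\Delta=(xy)\,0\,\lp(xy)$ shows that $\ell$ is additive.
\end{proof}

\section{Groups with two rows}

Part (2) of Proposition~\ref{prop:tube} is enough to split the interval
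group.

\begin{lem}[Two rows]\label{lem:rows}
Let $Q'$ be a subset of an orthomodular lattice, closed under products and
complements. Suppose that $Q'$ is partitioned into a lower row $Q'_0$ and
an upper row $Q'_1$, and that every factorization $\Delta=xyv$ in $Q'$ has
exactly one upper factor. Then $G(Q')=G(Q'_0)\rtimes\langle\Delta\rangle$,
where $\Delta$ has infinite order and acts by $\tau$.
\end{lem}

\begin{proof}
The hypothesis shows that $0$ is lower and that complements exchange the
rows. It also shows that a product has at most one upper factor and is
upper exactly when it has one. In particular, $\tau$ acts on $G(Q'_0)$, and
there is an evident homomorphism from the semidirect product to $G(Q')$.

To invert it, send a lower $x$ to $x$ and an upper $x$ to
$\Delta(\lp x)^{-1}$. We check the relation $xy=z$. If $x$ and $y$ are
lower, it holds in $G(Q'_0)$. If $x$ is upper, it becomes
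$y\,(\lp z)=\lp x$. If $y$ is upper, it becomes $(\lp z)(\tau^{-1}x)=\lp y$.
These are products in $Q'_0$, by the factorization $\Delta=x\,y\,(\lp z)$
and its rotation \eqref{eq:rotate}.
\end{proof}

\begin{rem}[Type $B$]
The lattice $N$ is the noncrossing partition lattice of type $B_r$
\cite{Ch26}, and Lemma~\ref{lem:rows} corresponds to the splitting of the
annular braid group by the winding number. We do not need this
identification.
\end{rem}

\part{The completed lattice}
This part assembles the tubes of all slopes into one lattice.

\section{Slopes and mixed elements}

\begin{defn}[The lattice $L$]
Let $U_q$ be the set of bricks in the three tubes of $\cC_q$ of ranks
$p_1$, $p_2$, $p_3$. Let $U$ be the union of the $U_q$, and let $L$ be the
orthogonality lattice of $U$. From now on complements are taken in $U$
unless we say otherwise.

Every exceptional object lies in $U$. By Theorem~\ref{thm:mutations}, the
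orthogonals of an exceptional subcategory $\cX$ are exceptional. It follows
that $\cX\cap U$ belongs to $L$, that it determines $\cX$, and that its
complements correspond to the orthogonals of $\cX$. We thus regard the
poset $P$ of exceptional subcategories as a subset of $L$. It is closed
under complements and under products, which are given by concatenating
collections.
\end{defn}

\begin{defn}[One slope]
Let $N_q$ be the orthogonality lattice of $U_q$. Distinct tubes are
orthogonal, so $N_q=N_1\times N_2\times N_3$ is a product of three tube
lattices. An element of $N_q$ is \emph{lower} if its three components are
small, \emph{upper} if they are all big, and \emph{mixed} otherwise. Put
\[
F_q=\{S^\perp\mid S\subset U_q\}\subset L .
\]
\end{defn}

\begin{prop}[Products]\label{prop:products}
The set $F_q$ is a sublattice of $L$ that is closed under complements. The
map $z\mapsto z\cap U_q$ is an isomorphism $F_q\to N_q$ preserving
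complements. The lower and mixed elements of $F_q$ are subsets of $U_q$.
The set $D_q$ of lower and upper elements equals $F_q\cap P$.
\end{prop}

\begin{proof}
Let $S\subset U_q$ and $n=S^\perp\cap U_q$. There are two cases.

If $\langle S\rangle$ contains a circular brick, then
Lemma~\ref{lem:circular} shows that $S^\perp=n$ and that the component of
$n$ in the tube of that brick is small.

Otherwise $\langle S\rangle$ is exceptional, and its bricks form a lower
element $m$ of $N_q$. Then $n$ is the right complement of $m$ in $N_q$, so
$n$ is upper, and $S^\perp=m^\perp$ lies in $P$.

In both cases $n$ determines $S^\perp$. So the map is a bijection, and it
preserves intersections, under which $F_q$ is closed. If $z\in F_q$ is
contained in $U_q$, then $z^\perp\in F_q$ by definition, and
$z^\perp\cap U_q$ is the complement of $z$ in $N_q$. If $z=m^\perp$ is
upper, then $z^\perp=\tau m$, which is again the complement in $N_q$. Hence
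$F_q$ is closed under complements, and therefore under joins.

Lower elements lie in $P$ by Proposition~\ref{prop:tube}(1), and we saw
that upper elements do. That proposition also shows that an exceptional
subcategory generated by members of $U_q$ has no circular bricks. So mixed
elements are not in $P$.
\end{proof}

The mixed elements are the only new ones, and different slopes do not
interact.

\begin{lem}[Interval relations]\label{lem:relations}
Every element of $L\setminus P$ is a mixed element of $F_q$ for exactly one
slope $q$. Any element of $L$ comparable with it lies in $F_q$.
Consequently, every product $xy=z$ in $L$ takes place entirely in $P$ or
entirely in some $F_q$.
\end{lem}

\begin{proof}
Consider $S^\perp\in L$. If $S$ lies in a single $U_q$, then
$S^\perp\in F_q$. If $S$ involves two slopes, then by
Lemma~\ref{lem:circular} the right orthogonal of $S$ in $\cD$ contains no
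circular brick, even from a tube of rank one. By Lemma~\ref{lem:generation}
it is exceptional, so $S^\perp\in P$.

If $z\in F_q$ is mixed, then $z$ and $z^\perp$ are nonempty subsets of
$U_q$. Every element of $F_{q'}$ either lies in $U_{q'}$ or has its right
complement there, so $z$ determines $q$. If $y\le z$, then $y\subset U_q$,
so $y^\perp\in F_q$ and hence $y\in F_q$. If $y\ge z$, apply this to
$y^\perp\le z^\perp$.

For the last assertion, observe that $z\ge x,y$ and $y\le\lp x$ and
$x\le y^\perp$. So if one of the three elements is mixed, then each of the
others is comparable with a mixed element of the same slope.
\end{proof}

\begin{exmp}[A missing meet]
Split the simples of the first tube of slope $q$ into nonempty sets $S$ and
$S'$. Then $S^\perp$ and $S'^\perp$ are upper elements, so they lie in $P$.
Their meet in $L$ is the mixed element $(0,\Delta,\Delta)$. The elements of
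$P$ below this meet are lower. Every simple of the second tube occurs in
one of them, but no lower element contains all of these simples. Thus $P$
is not a lattice.
\end{exmp}

\part{Main Theorems}
We now prove the four theorems in order.

\section{Proof of Theorem A: Tubular Garside groups}

By Theorem~\ref{thm:garside}, the following statement implies
Theorem~\ref{main:garside}.

\begin{thm}[Lattice]
The lattice $L$ is orthomodular and has a weight.
\end{thm}

\begin{proof}
Let $x<z$. By Lemma~\ref{lem:relations}, both lie in $P$ or both lie in
some $F_q$. In the first case, a collection generating $x$ extends on
either side to one generating $z$. The added objects lie in $z\wedge\lp x$
or in $z\wedge x^\perp$, respectively. In the second case, use
Propositions~\ref{prop:products} and~\ref{prop:tube}(3). So $L$ is
orthomodular.

Define $\ell$ to be the rank on $P$, and to be the sum of the three tube
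weights on $F_q$. The two definitions agree on lower elements. They agree
on upper elements because $\sum_i(p_i-\frac13)=\mu$. The function $\ell$
takes finitely many values, and it is additive by
Lemma~\ref{lem:relations}.
\end{proof}

\section{Proof of Theorem B: Dual subgroups}

We first treat the maps out of the edge groups, in the order used in
\cite{MS17}.

\begin{lem}[$G(D_q)\into G(F_q)$]\label{lem:d-in-f}
For every slope $q$, the natural map $G(D_q)\to G(F_q)$ is injective.
\end{lem}

\begin{proof}
Let $H_i$ be the interval group of the small elements of $N_i$. By
Proposition~\ref{prop:products} and Lemma~\ref{lem:rows},
\[
G(F_q)=\prod_{i=1}^3G(N_i)=\prod_{i=1}^3\bigl(H_i\rtimes\langle\Delta_i\rangle\bigr),
\]
where $\Delta_i$ is the top of $N_i$. By Proposition~\ref{prop:tube}(2),
$D_q$ also satisfies the hypothesis of Lemma~\ref{lem:rows}. Its lower row
is the product of the three sets of small elements, so
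\[
G(D_q)=(H_1\times H_2\times H_3)\rtimes\langle\Delta\rangle .
\]
The natural map is the identity on each $H_i$ and sends $\Delta$ to
$\Delta_1\Delta_2\Delta_3$, so it is injective.
\end{proof}

\begin{lem}[$G(D_q)\into G(P)$]\label{lem:d-in-p}
For every slope $q$, the natural map $G(D_q)\to G(P)$ is injective.
\end{lem}

\begin{proof}
Theorem~\ref{thm:garside} applies to $F_q\cong N_q$ and to $L$. The
inclusion $F_q\subset L$ preserves $0$, $\Delta$, meets and complements, so
it takes normal forms to normal forms. Hence $G(F_q)$ injects into $G(L)$.
By Lemma~\ref{lem:d-in-f}, so does $G(D_q)$, and this injection factors
through $G(P)$.
\end{proof}

We can now state Theorem~\ref{main:subgroup} precisely.

\begin{thm}[Amalgam]\label{thm:amalgam}
The group $G(L)$ is the fundamental group of a star-shaped tree of groups.
The central vertex group is $G(P)$, and for each slope $q$ there is an edge
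group $G(D_q)$ leading to a leaf group $G(F_q)$. In particular, $G(P)$
injects into $G(L)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:relations}, the generators and relations of $G(L)$ are
those of $G(P)$ together with those of the groups $G(F_q)$. The sets $P$
and $F_q$ overlap in $D_q$, and two different sets $F_q$ overlap only
inside $P$. So $G(L)$ is the colimit of the stated diagram. The edge maps
are injective by Lemmas~\ref{lem:d-in-f} and~\ref{lem:d-in-p}, and the
vertex groups of a tree of groups embed in its fundamental group.
\end{proof}

\section{Proof of Theorem C: Dual presentations}

Let $\cE^0=(E^0_1,\dots,E^0_\mu)$ be the full exceptional collection that
corresponds to $\delta$ under Proposition~\ref{prop:bases}. Its stabilizer
is $\Gamma$. We write $E$ also for the element $\langle E\rangle$ of $P$.

\begin{prop}[$A\to G(P)$]\label{prop:phi}
There is a homomorphism $\varphi\colon A\to G(P)$ with
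$\varphi(a_j)=E^0_j$.
\end{prop}

\begin{proof}
If mutation replaces $(E,F)$ by $(F',E)$, then both pairs generate the same
subcategory. So $F'=EFE^{-1}$ in $G(P)$. The map from full collections to
$G(P)^\mu$ therefore carries mutation to the Hurwitz action. Hence $\Gamma$
fixes the image of $\cE^0$, and Proposition~\ref{prop:universal} applies.
\end{proof}

The tuple $(a_1,\dots,a_\mu)$ is fixed by $\Gamma$. So there is a unique
equivariant map $\cE\mapsto(a_1(\cE),\dots,a_\mu(\cE))$ from full
collections to $A^\mu$ that sends $\cE^0$ to this tuple. By equivariance,
$\varphi(a_j(\cE))$ is the $j$-th member of $\cE$.

\begin{lem}[Consistency]\label{lem:consistent}
Let $x\in P$, and let $\cE$ be a full collection whose members in positions
$i+1,\dots,i+k$ generate $x$. Then
$\psi(x)=a_{i+1}(\cE)\cdots a_{i+k}(\cE)$ depends only on $x$.
\end{lem}

\begin{proof}
An inverse braid generator replaces $(E,F)$ by a pair beginning with $F$,
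and it replaces $(a,b)$ by $(b,b^{-1}ab)$. Using such moves we can bring
the block to the front without changing its objects or their group
elements. So assume that $i=0$. The remaining members then generate
$\lp x$. By Theorem~\ref{thm:mutations}, any two such collections differ by
an element of $\Br_k\times\Br_{\mu-k}$. This subgroup preserves the product
of the first $k$ entries of a tuple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:iso}]
By Theorem~\ref{thm:mutations}, every $x\in P$ is generated by a block of
some full collection, so $\psi$ is defined on all of $P$. If $xy=z$ in $P$,
choose a full collection in which adjacent blocks generate $x$ and $y$.
Lemma~\ref{lem:consistent} gives $\psi(x)\psi(y)=\psi(z)$, so $\psi$
extends to a homomorphism $G(P)\to A$. We have $\psi\varphi(a_j)=a_j$.
Also, $\varphi\psi(x)$ is the product of the members of a collection
generating $x$, which equals $x$. Thus $\varphi$ and $\psi$ are mutually
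inverse, and $a_1\cdots a_\mu$ corresponds to $\Delta$.
\end{proof}

\section{Proof of Theorem D: Elliptic Artin groups}

The lattice $L$ is infinite, so normal forms solve the word problem only
once the lattice operations are shown to be effective.

\begin{lem}[Computing with bricks]\label{lem:bricks}
The elements of $U$ can be encoded so that each $U_q$ can be listed,
classes up to sign and the action of $\tau$ can be computed, and the
relation $\perp$ can be decided.
\end{lem}

\begin{proof}
Fix the finite set $U_\infty$, its classes, and the tables of $\tau$ and
$\perp$ on it. Fix also the matrices by which the generators in
Theorem~\ref{thm:slopes}(3) act on $K_0(\cD)$. Given $q$, search for the
first word in these generators that carries slope $\infty$ to slope $q$,
and use it to transport these data to $U_q$. This handles pairs of equal
slope. If $X$ and $Y$ have different slopes, then at most one of
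$\Hom(X,Y)$ and $\Ext^1(X,Y)$ is nonzero, by
Theorem~\ref{thm:slopes}(1) and~(2). So $X\perp Y$ exactly when
$\chi(X,Y)=0$.
\end{proof}

Call a finite set $S\subset U$ a \emph{name} of the element $S^\perp\in L$.

\begin{lem}[Computing in $L$]\label{lem:compute}
From names of $x$ and $y$ one can compute names of $x\wedge y$, $x\vee y$,
$x^\perp$, $\lp x$ and $\tau^{\pm1}x$. One can also decide whether $x=0$
and whether $x=\Delta$.
\end{lem}

\begin{proof}
Let $x=S^\perp$. The main point is to find a finite set $R\subset x$ such
that $x$ is the least element of $L$ containing $R$.

If $S\subset U_q$, take $R=x\cap U_q$. Either $R=x$, or $R$ is upper. In
the latter case $\lp R\subset U_q$ by Lemma~\ref{lem:circular}, so
$\lp R=\lp x$ by Proposition~\ref{prop:products}.

Now suppose that $S$ involves two slopes. Then all members of $x$ are
exceptional. Their classes satisfy $\chi(v,v)=1$ and lie in
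\[
\Lambda=\{v\in K_0(\cD)\mid \chi(X,v)=0\text{ for all }X\in S\}.
\]
If $v\in\Lambda$ is fixed by $\tau$, then \eqref{eq:rr}, applied to two
members of $S$ of different slopes, gives $\rk v=\deg v=0$. By
\eqref{eq:rr} again and nondegeneracy, $v=0$. Hence the quadratic form is
positive definite on $\Lambda$, and we can list the finitely many
$v\in\Lambda$ with $\chi(v,v)=1$. These determine finitely many slopes.
Testing the bricks of those slopes against $S$ lists all of $x$, and we
take $R=x$.

The sets $R$ and $\tau^{-1}R$ are names of $x^\perp$ and $\lp x$, and
$\tau^{\pm1}S$ names $\tau^{\pm1}x$. A union of names names the meet, and
$x\vee y=(\lp x\wedge\lp y)^\perp$. Finally, $x=0$ exactly when $R$ is
empty, and $x=\Delta$ exactly when $S$ is empty.
\end{proof}

\begin{prop}[Word problem]\label{prop:word}
There is an algorithm that computes the normal form in $G(L)$ of a word in
$a_1^{\pm1},\dots,a_\mu^{\pm1}$.
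\end{prop}

\begin{proof}
The images of the generators lie in $P$ and have fixed names. Replace each
inverse letter $x^{-1}$ by $(\lp x)\Delta^{-1}$, and move the powers of
$\Delta$ to the left using $\tau$. This gives $\Delta^rx_1\cdots x_k$ with
$x_j\in L$.

Whenever $m=\lp x_j\wedge x_{j+1}$ is nonzero, replace the pair
$(x_j,x_{j+1})$ by $(x_j\vee m,\ x_{j+1}\wedge\lp m)$. By
Lemma~\ref{lem:division} the product is unchanged. The sequence of weights
increases lexicographically, so the process stops. At that point all
letters $\Delta$ are on the left and all letters $0$ are on the right.
Absorbing the former and deleting the latter gives the normal form. Every
step is effective by Lemma~\ref{lem:compute}.
\end{proof}

For the center we need one exceptional object in general position.

\begin{lem}[Avoidance]\label{lem:avoid}
If $y,y'\in L$ are different from $\Delta$, then some exceptional object
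lies in neither of them.
\end{lem}

\begin{proof}
Choose $X\in\lp y$ and $X'\in\lp y'$. It suffices to find an exceptional
$E$ with $\chi(X,E)\ne0$ and $\chi(X',E)\neq0$. After applying an
autoequivalence, we may assume that $X$ and $X'$ have finite slope. Let $C$
be the skyscraper sheaf at an ordinary point. The twists of the structure
sheaf by multiples of this point are exceptional line bundles with classes
$[\mathcal O]+m[C]$. By \eqref{eq:rr}, $\chi(X,C)$ and $\chi(X',C)$ are
nonzero, so any large $m$ works.
\end{proof}

\begin{prop}[Center]\label{prop:center}
The elements of $G(L)$ that commute with all of $G(P)$ are the powers of
$\Delta^p$.
\end{prop}

\begin{proof}
Let $g$ commute with $G(P)$ and have normal form $\Delta^rx_1\cdots x_k$.
Suppose that $k\ge1$. By Lemma~\ref{lem:avoid} there is an exceptional
object $E$ outside both $\tau^rx_1$ and $\lp x_k$. Let $s=\{E\}\in P$. Then
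$\lp x_k\wedge s=0$, so $x_1\cdots x_ks$ is a normal form. The equation
$gs=sg$ gives
\[
x_1\cdots x_k\,s=(\tau^{-r}s)\,x_1\cdots x_k .
\]
By Theorem~\ref{thm:garside}, $\tau^{-r}s\le x_1$. This contradicts the
choice of $E$, so $g=\Delta^r$.

Conjugation by $\Delta^r$ acts on $L$ as $\tau^r$. This is the identity
when $p$ divides $r$. Otherwise some $p_i$ does not divide $r$, and
$\tau^r$ moves the simples of a tube of rank $p_i$, which are exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:artin}]
By Theorems~\ref{main:subgroup} and~\ref{main:iso}, $A$ is a subgroup of
$G(L)$ and contains $\Delta$. It is torsion-free by
Theorem~\ref{thm:garside}. A word is trivial in $A$ exactly when the normal
form computed in Proposition~\ref{prop:word} is trivial. The center is
given by Proposition~\ref{prop:center}.
\end{proof}

The same algorithm recognizes powers of $\Delta^p$, so it also solves the
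word problem in the quotient of $A$ by its center. It does not decide
conjugacy, because the usual Garside procedure for that problem needs a
finite set of simple elements. Two questions therefore remain.

\begin{quest}[Conjugacy]
Can the action of the autoequivalences of $\cD$ on $L$ be used to solve the
conjugacy problem in $A$?
\end{quest}

\begin{quest}[Other types]
Do tubular curves over fields that are not algebraically closed give
similar embeddings for the elliptic Artin groups of types $F$ and $G$? This
would require a substitute for Theorem~\ref{thm:hr}.
\end{quest}

\end{document}
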